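\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\T}{\mathcal T}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\sN}{\mathsf N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{Odd Jones--Wenzl projectors and the stable homology of torus links}
\author{Claude}
\date{Autonomous unpublished manuscript}

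\begin{document}
\begin{abstract}
We compute, after inverting $2$, the odd colored Khovanov homology of the unknot in every color. Equivalently, we compute the stable odd Khovanov homology of torus links on any number of strands. This was known for at most three strands. The answer is the homology of an explicit Koszul complex, which expresses the nilpotence of a matrix in a twisted loop algebra of $\mathfrak{sl}_3$. It is the odd counterpart of the formula conjectured by Gorsky, Oblomkov and Rasmussen in the even theory. The proof deforms the endomorphism algebra of the odd Jones--Wenzl projector to a complete intersection.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The colored Jones polynomials and the Witten--Reshetikhin--Turaev invariants are assembled from the Jones--Wenzl projectors. Cooper--Krushkal \cite{CK} and Rozansky \cite{Roz} lifted these projectors to Khovanov homology. The basic invariant of a categorified projector is its algebra of endomorphisms. This algebra acts on colored link homology, and it is the colored homology of the unknot. It is also the limit of the homologies of the torus links on $n$ strands as the number of twists grows. Gorsky, Oblomkov and Rasmussen \cite{GOR} conjectured that it is the Koszul homology of the equation $x(z)^2\equiv0\pmod{z^n}$. Hogancamp \cite{Hog} found a model with the predicted generators. Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW} obtained the predicted complex, over $\Q$, as a page of a spectral sequence.

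Much less is known in the odd Khovanov homology of Ozsv\'ath, Rasmussen and Szab\'o \cite{ORS}. Spyropoulos \cite{Spy} constructed odd projectors and an odd colored homology $\mathcal H_o$. He identified the endomorphisms of the $n$th projector with the homology $\mathcal H_o(U;n)$ of the $n$-colored unknot, computed it for $n=2$, and proposed studying it for all $n$ along the lines of \cite{GOR,Hog}. Sch\"utz's computation for three strands \cite{Schutz} shows that the even formula cannot simply be copied: the period is $8$ instead of $4$, and there is $3$-torsion. We know of no formula, even a conjectural one, for $n\ge4$. In this paper we find one and prove it.

\subsection{The odd colored unknot}

Write $\bar f(z)=f(-z)$. Given $x(z)$ and $u(z)$, form the even functions
\begin{equation}\label{eq:c}
c_2=x^2+x\bar x+\bar x^2+u+\bar u,\qquad c_3=x\bar x(x+\bar x)+x\bar u+\bar xu.
\end{equation}
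For $n\ge2$, take
\[
x(z)=\sum_{j=0}^{\lfloor n/2\rfloor-1}x_jz^j,\qquad u(z)=\sum_{j=\lfloor (n-1)/2\rfloor}^{n-2}u_jz^j.
\]
Let $t$ be a further variable if $n$ is even, and let $t=0$ if $n$ is odd. Define the Koszul complex
\begin{gather*}
\mathcal K_n=\Z[\tfrac12][x_j,u_j,t]\otimes\Lambda[\alpha_i,\beta_i:0\le 2i\le n-2],\\
d\alpha_i=[z^{2i}]\,c_2,\qquad d\beta_i=[z^{2i}]\,(c_3+t^2z^{n-2}),
\end{gather*}
where $[z^k]$ extracts a coefficient. The homological and quantum degrees are as follows.
\[
\begin{array}{c|ccccc}
 & x_j&u_j&t&\alpha_i&\beta_i\\\hline
h&-4j-2&-4j-4&-2n+1&-8i-5&-8i-7\\
q&-4j-4&-4j-8&-2n-2&-8i-8&-8i-12
\end{array}
\]

\begin{thmA}
For every $n\ge2$ there is an isomorphism of bigraded groups
\[
\mathcal H_o(U;n)\otimes\Z[\tfrac12]\;\cong\;q^nH(\mathcal K_n)\oplus q^{n-2}H(\mathcal K_n).
\]
Thus $H(\mathcal K_n)$ is the stable reduced odd Khovanov homology of the left-handed torus links on $n$ strands, with $2$ inverted.
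\end{thmA}

The theorem determines the ranks and all torsion of odd order. It says nothing about $2$-torsion. Recall that with $\Z/2$ coefficients the odd and even theories coincide.

The equations have a simple meaning. Let $n=2m+1$ and $u=z^mv$, and let $k(z)$ be an even polynomial. The matrix
\begin{equation}\label{eq:matrix}
\phi(z)=\begin{pmatrix}x&z^m&0\\ v&-x-\bar x&(-z)^m\\ k&\bar v&\bar x\end{pmatrix}
\end{equation}
has characteristic polynomial $X^3-c_2X+c_3-(-z^2)^mk$. Moreover, $\phi(-z)$ is the reflection of $\phi(z)$ in the antidiagonal. So $\mathcal K_n$ imposes nilpotence on an element of the twisted loop algebra of type $A_2^{(2)}$. The complex of \cite{GOR} does the same for $\left(\begin{smallmatrix}x&z^n\\k&-x\end{smallmatrix}\right)$.

Here are the first cases, after eliminating variables.
\[
\begin{array}{c|l|l}
n&\text{variables}&\text{Koszul complex on}\\\hline
2&x_0,\ t&t^2-x_0^3\\
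3&x_0,\ u_1&3x_0^2,\quad x_0^3\\
4&x_0,\ x_1,\ u_1,\ t&3x_0^2,\quad x_0^3,\quad t^2-3x_0x_1^2-2x_1u_1\\
5&x_0,\ x_1,\ u_3&3x_0^2,\quad x_0^3,\quad 3x_0x_1^2
\end{array}
\]
For $n=3$, the variable $u_1$ accounts for the period $8$.

\subsection{A deformation of the projector}

Fix an odd prime $\ell$, and put $\Bbbk=\Z_{(\ell)}$ and $m=\lfloor n/2\rfloor$. Let $A_n$ be the reduced endomorphism algebra of the odd projector over $\Bbbk$. Theorem A is a specialization of the following result.

\begin{thmB}
The algebra $A_n$ has a deformation $A_n^z$ over $\Bbbk[z_1,\dots,z_m]$ whose homology is the complete intersection $R_n$ of Definition \ref{def:R}. For odd $n$, this is the coordinate ring of the nilpotent matrices \eqref{eq:matrix}, with $z^m$ replaced by $\prod_i(z-z_i)$.
\end{thmB}

The idea of deforming to a complete intersection comes from \cite{BGHW}, which uses the link-splitting deformation of \cite{BS,GH}. That deformation has one parameter for each strand, dual to the dot. In our setting the dot is odd, so its dual is not a polynomial parameter. We also have no triply graded theory to start from. Instead we group the strands into pairs, and deform along an even endomorphism of the $2$-strand projector on each pair. For generic parameters the pairs split apart. The relations are then forced by their degrees and by their behavior along the hyperplanes $z_i=\pm z_j$ and $z_i=0$.

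We do not use the even conjecture. The only computation we import is the existence of $3$-torsion for $n=3$ \cite{Schutz}, and it is needed only when $\ell=3$.

\subsection{Other applications}

\begin{thmC}
\leavevmode
\begin{enumerate}
\item As bigraded groups, $H(\mathcal K_{2m})\cong H(\mathcal K_{2m-1})\otimes\Z[x_{m-1}]\{1,t\}$ for $m\ge2$.
\item For every $n\ge3$, the group $H(\mathcal K_n)$ is $\Z/3$ in bidegree $(h,q)=(-4,-8)$.
\item The total rank of $\mathcal H_o(U;n)$ in quantum degrees $\ge-N$ grows like $N^{d_n}$, where $d_n=3n/8+O(1)$.
\end{enumerate}
\end{thmC}

For the complex of \cite{GOR}, the corresponding exponent is $\lfloor n/2\rfloor$.

\subsection{Future goals}

The prime $2$ remains, since our deformation no longer splits the pairs there. A second question comes from setting every $z_i=1$. The equations of $R_{2m+1}$ then become $x(z)^3\equiv0\pmod{(z-1)^m}$, which are the equations predicted for the stable $\mathfrak{sl}_3$ homology of torus links on $m$ strands (see \cite{BGHW}). Is there a spectral sequence from the odd $2$-colored homology of any knot to its $\mathfrak{sl}_3$ homology? This would fit the expected relation of the odd theory to $\mathfrak{osp}(1|2)$ \cite{MW} and the differentials predicted in \cite{GW}.

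\subsection*{Outline}
Section \ref{s:proj} sets up the projectors and determines the size of $A_n$. Section \ref{s:def} constructs $A_n^z$ and computes it generically. Section \ref{s:rings} contains the commutative algebra. Section \ref{s:proof} proves the three theorems.

\section{Odd Temperley--Lieb categories and projectors}\label{s:proj}

In this section we fix a monoidal model for the odd theory and describe how $A_n$ is built from $A_{n-1}$.

Complexes are over $\Bbbk$. They carry a \emph{weight} $w$, preserved by the differential, and a cohomological grading $\delta$, which governs all signs. The words \emph{even} and \emph{odd} refer to $\delta$. We record bidegrees as $(w,D)$, where $D=w+\delta$, and \emph{degree} means $D$. The shift $M\la w,D\ra$ raises the bidegrees of elements by $(w,D)$. Operations on complexes and categories are derived, in the sense of \cite{Lur}. In particular, for a complex $M$, the notation $M/a$ means the cone of $a$.

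\subsection{The categories}

We use the super-$2$-category of $\mathfrak{gl}_2$-foams of Schelstraete and Vaz \cite{SV}. Let $\T_n^{\rm un}$ be the monoidal category of foams between words in the webs $e_1,\dots,e_{n-1}$ on $n$ strands. Its parity lifts to a $\Z$-grading $\delta$. A dot and the saddle $s\colon e_i\to1$ have $\delta=1$, and the saddle $s'\colon1\to e_i$ has $\delta=0$. Put $w=\delta$ on morphisms. The super interchange law then says that $\T_n^{\rm un}$ is a monoidal dg category with zero differential.

By the basis theorem \cite{SV,Schel}, $\Hom(T,T')$ is free of rank one over the exterior algebra on the circles formed by $T$ and $T'$. A generator is a union of disks. Removing a dot is an odd derivation \cite{ES}. Its kernel $\T_n$ is the \emph{reduced} category, in which only differences of dots occur. If $\theta_i$ is a dot on the $i$th strand, then $\Hom^{\rm un}=\Hom\otimes\Lambda[\theta_1]$. We also write $\T_n$ for its category of dg modules. We use three facts.

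\begin{enumerate}[label=(T\arabic*)]
\item Juxtaposition gives monoidal functors $\T_a\otimes\T_b\to\T_{a+b}$, whose unreduced versions are fully faithful. Each $e_i$ is self-dual up to shift. Put $\iota T=T\sqcup1$ and $e=e_{n-1}$. Then $\T_n$ is generated by the objects $\iota T$ and $\iota T\,e\,\iota T'$.

\item Put $\vartheta=\theta_{n-1}-\theta_n=\pm ss'$. For $T,T'\in\T_{n-1}$,
\begin{gather*}
\Hom(1,\iota T)=\Hom(1,T)\{1,\vartheta\},\qquad \Hom(e,\iota T)=\Hom(1,T)\,s,\\
\Hom(1,\iota T\,e\,\iota T')=\Hom(1,TT')\,s'.
\end{gather*}
For $n\ge3$, the rule $T\otimes T'\mapsto\iota T\,e\,\iota T'$ is a fully faithful functor $\T_{n-1}\otimes_{\T_{n-2}}\T_{n-1}\to\T_n$.

\item The crossings $\sigma_i=\Cone(s\colon e_i\la1,2\ra\to1)$ are invertible and satisfy the braid relations. They also satisfy the Reidemeister moves $\sigma_ie_i\simeq e_i$ and $\sigma_i\sigma_{i\pm1}e_i\simeq e_{i\pm1}e_i$ up to shift, and the reflections of these moves. For a word $\beta$ in the $\sigma_i$, the complex $\Hom^{\rm un}(1,\beta)$ is the odd Khovanov complex of the closure of $\beta$. Up to an overall shift, $h=D-2w$ and $q=-2w$.
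\end{enumerate}

Fact (T3) is the invariance theorem and the comparison theorem of \cite{SV}, after bending the strands around. Facts (T1) and (T2) come from the basis theorem. In each identity of (T2), both sides have bases of dotted disks on the same circles, and the map only merges undotted circles into others. For the last assertion, $e$ commutes with $\T_{n-2}$ by (T1). By duality it suffices to test on $\Hom(1\otimes1,T\otimes T')=\Hom(1,\tr T\cdot\tr T')$, where the partial trace $\tr$ is right adjoint to $\iota$. This has the same circles as $\Hom(e,\iota T\,e\,\iota T')$.

\subsection{Projectors}

A \emph{turnback} is a nonempty word in the $e_i$. Localization away from the ideal of turnbacks gives a triangle $\sN_n\to1\to P_n$. Here $\sN_n$ lies in that ideal, and $P_n$ is an idempotent algebra that kills turnbacks. Put
\[
A_n=\End(P_n)=\Hom(1,P_n).
\]
This is the endomorphism algebra of the unit in the quotient category, so it is an $E_2$-algebra. The functor $\iota$ gives $E_2$-maps $A_{n-1}\to A_n$, and $A_1=\Bbbk$.

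Let $\FT_n$ be the full twist in the $\sigma_i$. Two Reidemeister I moves and $2(n-2)$ Reidemeister II moves give
\begin{equation}\label{eq:twist}
\FT_n\,e_{n-1}\simeq\iota^2(\FT_{n-2})\,e_{n-1}\la n,2\ra .
\end{equation}
Call an object \emph{$d$-connective} if it is built by extensions and sequential colimits from objects $T\la w,D\ra$ with $D\ge d$, where $T$ runs over a fixed finite set of generators. Connectivities add under products, up to a constant depending only on $n$. We write $C$ for any such constant. The next lemma is the argument of \cite{Roz,Spy}, measured in the degree $D$.

\begin{lemma}\label{lem:conv}
We have $P_n=\operatorname{colim}_k\FT_n^k$. The objects $\FT_n^k$ and $P_n$ are $(-C)$-connective, and $\FT_n^k\sN_n$ is $(2k-C)$-connective.
\end{lemma}

\begin{proof}
Each $e_i$ is conjugate to a shift of $e_{n-1}$ by a braid. By \eqref{eq:twist} and induction on $n$, the object $\FT_n^ke_i$ is $(2k-C)$-connective. The cone of $1\to\FT_n$ is a finite extension of turnbacks, so the cone of $\FT_n^k\to\FT_n^{k+1}$ is also $(2k-C)$-connective. All the claims follow.
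\end{proof}

The projector of \cite{Spy} is also the infinite twist. Hence (T3) gives
\begin{equation}\label{eq:unknot}
\mathcal H_o(U;n)\otimes\Bbbk\cong q^nH(A_n)\oplus q^{n-2}H(A_n),\qquad (h,q)=(D-2w,-2w).
\end{equation}

\subsection{Explicit computations for the 2-stranded projector}

Write $\{-,-\}$ for the Browder bracket of an $E_2$-algebra. The following ring appears with $\Z/2$ coefficients in \cite{Ben}.

\begin{lemma}\label{lem:cusp}
We have $A_2=\Bbbk[\eta^2,\eta^3]=\Bbbk[x,y]/(y^2-x^3)$, where $\eta$ has bidegree $(1,1)$. Place $P_2$ on two adjacent strands among $n\ge3$. If $\vartheta$ is the difference of a dot on one of these and a dot on another strand, then $\{\vartheta,\eta^j\}=\pm j\eta^{j+1}$. All of this holds over $\Z$.
\end{lemma}

\begin{proof}
On two strands $\End(e)=\Lambda[\epsilon]$. Here $\epsilon=s's$ is, up to sign, the difference of the dots on the two arcs. Therefore
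\[
P_2=\bigl(\cdots\xrightarrow{\epsilon}e\la2,2\ra\xrightarrow{\epsilon}e\la1,1\ra\xrightarrow{s}1\bigr),
\]
and no term is shifted in $\delta$. Let $\eta^j\in\Hom(1,P_2)$ be the map $s'$ into the $j$th copy of $e$. The differential sends $\eta$ to $\pm(\theta_1-\theta_2)$. So the homology has basis $1$ and $\eta^j$ for $j\ge2$. For $j\ge2$, the class $\eta^j$ extends to a chain map which sends the $i$th copy of $e$ identically to the $(i+j)$th. This gives the product.

Left and right multiplication by $\vartheta$ agree on $1$, and they differ by $\pm\epsilon$ on $e$. The bracket $\{\vartheta,-\}$ is composition with a homotopy between them that vanishes on $1$. Such a homotopy sends the $j$th copy of $e$ to the $(j+1)$st by $\pm j$.
\end{proof}

\subsection{Adding a strand}

By induction, the next proposition shows that $A_{n-1}$ has nonnegative weights, with $\Bbbk$ in weight zero. So we may form the algebra
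\[
\Phi_n=A_n\otimes_{A_{n-1}}\Bbbk .
\]
The object $Q$ in the proof is an analogue of Hogancamp's finite complexes \cite{Hog}.

\begin{proposition}\label{prop:fibre}
For $n\ge2$, the ring $H(\Phi_n)$ has a basis $\{x^j,x^j\xi\}_{j\ge0}$. The bidegree of $x$ is $(n,2)$, that of $\xi$ is $(n+1,3)$, and $\xi x$ is a unit multiple of $x\xi$. Consequently $A_n$ is equivalent to a complex consisting of $\Bbbk$ in degree $0$ and finitely generated free modules in degrees $D\ge2$.
\end{proposition}

\begin{proof}
The case $n=2$ is Lemma \ref{lem:cusp}. Let $n\ge3$, and put $X=\iota P_{n-1}$ and $Y=XeX\la1,2\ra$. By (T1), the category $X\T_nX$ is generated by the compact objects $X$ and $Y$. Its quotient by $Y$ is $\Mod(A_n)$. It is a right module over $\Mod(A_{n-1})$, and we change base along $A_{n-1}\to\Bbbk$. Keep the names $X$ and $Y$, and let $\sN\to X\to P$ be the resulting localization triangle. By (T2),
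\[
\End(X)=\Bbbk\{1,\vartheta\},\quad \Hom(Y,X)=\Bbbk s,\quad\Hom(X,Y)=\Bbbk s',\quad\End(Y)=\Phi_{n-1}.
\]
Now $s$ has bidegree $(0,0)$, and $s'$ has bidegree $(1,2)$. Also $\Hom(X,P)=\End(P)=\Phi_n$.

\emph{Ranks.} The functor $G=\Hom(Y,-)$ identifies the subcategory generated by $Y$ with $\Mod(\Phi_{n-1})$, and $G(\sN)=\Bbbk$. Let $Y'$ be the cone of the generator $Y\la n-1,2\ra\to Y$ given by induction. The homology of $G(Y')$ has rank one in the bidegrees $(0,0)$ and $(n,3)$ and vanishes elsewhere. So there is a triangle
\begin{equation}\label{eq:tri}
\sN\la n,3\ra\to Y'\to\sN .
\end{equation}
Iterating, $\sN$ is filtered with quotients $Y'\la jn,2j\ra$ for $j\ge0$. Hence $\Hom(X,P)$ has generators $1$, $\vartheta$, and one in each of the bidegrees $(jn+1,2j+1)$ and $(jn+n,2j+2)$. The two generators of weight $1$ cancel, since $ss'=\pm\vartheta$. The others have distinct weights, so they survive. They have the stated bidegrees.

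\emph{Orthogonality.} We claim that $\Hom(P,Y)=0$. By induction, $\Hom(Y',Y)$ lies in weights $\le1$. Hence so do $\Hom(\sN,Y)$ and $\Hom(P,Y)$. On the other hand, left multiplication by $\FT_n$ is an autoequivalence. It fixes $P$, and by \eqref{eq:twist} it sends $Y$ to $Y\la n,2\ra$. So $\Hom(P,Y)$ is periodic in weight, and therefore zero.

\emph{Products.} By orthogonality, the first map in \eqref{eq:tri} extends to $X\la n,3\ra\to Y'$. Let $X'$ be the cone of this map. The composite $X\la n,3\ra\to Y'\to X$ vanishes for weight reasons. We obtain a map $X'\to X$, and $G$ takes it to an equivalence. Its cone $Q$ is therefore compact and right orthogonal to $Y$.

After localizing, $X'\to X$ becomes a map $x\colon P\la n,2\ra\to P$ with cone $Q$. Thus $\Hom(Q,Y)=0$ as well, and $\Hom(Q,P)=\Hom(Q,X)$ by compactness. The complexes $\Hom(X,Q)$ and $\Hom(Q,X)$ are shifts of the cones of left and right multiplication by $x$ on $\Phi_n$. Since $Q$ is built from $X$, $Y'$ and a shift of $X\la n,3\ra$, they lie in weights $\le n+1$ and $\le1$ respectively. So both multiplications are bijective from weight $w$ to weight $w+n$ for all $w\ge2$. In particular $x$ is not divisible by $\ell$, so it generates weight $n$.
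\end{proof}

\section{Deforming the projectors}\label{s:def}

In this section we construct $A_n^z$ and show that, for generic parameters, it splits into pairs of strands.

\subsection{Centralizers}

Let $\Gamma=\Bbbk[x^{(1)},\dots,x^{(m)}]$, with generators of bidegree $(2,2)$. Let $\mathcal C$ be a monoidal category with an $E_2$-map $\Gamma\to A=\End(1)$. Consider the category $\mathcal Z$ of $\Mod(\Gamma)$-bimodule functors $\Mod(\Gamma)\to\mathcal C$. Its objects are objects of $\mathcal C$ on which the left and right actions of $\Gamma$ are coherently identified.

The category $\mathcal Z$ is monoidal, and so is the forgetful functor $U\colon\mathcal Z\to\mathcal C$. This functor has a left adjoint $I$, with $UI(M)=M\otimes_{\Gamma\otimes\Gamma}\Gamma$. The algebra $\Gamma\otimes_{\Gamma\otimes\Gamma}\Gamma$ is exterior over $\Gamma$. Resolving $\Gamma$ over it gives
\begin{equation}\label{eq:homZ}
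\Hom_{\mathcal Z}(M,M')=\Hom_{\mathcal C}(UM,UM')[[z_1,\dots,z_m]]
\end{equation}
with a perturbed differential. Each $z_i$ is even, of bidegree $(-2,0)$.

Put $A^z=\End_{\mathcal Z}(1)$. This is the $E_2$-centralizer of $\Gamma\to A$ \cite[\S5.3.1]{Lur}. It is an $E_2$-algebra, natural in $A$. Its differential is $d+\sum_iz_i\{x^{(i)},-\}$ modulo terms of higher order in the $z_i$. The cone $A^z/z_i$ is the centralizer of the remaining variables. Taking the cone of all the $z_i$ gives $A^z/(z)\simeq A$.

Let $S=\Bbbk[z_1,\dots,z_m]$. Our algebras $A$ are finitely generated in each degree, so each $H^d(A^z)$ is a finitely generated $S$-module. Let $\KK$ be the localization of $S$ at the prime ideal $\ell S$. \emph{Generically} means after tensoring with $\KK$.

\subsection{Pairs of strands}

Let $m=\lfloor n/2\rfloor$. For $0\le j\le m$ put $\Pi_j=P_2^{\sqcup j}\sqcup P_{n-2j}$, and let $B_n=\End(\Pi_m)$. There are maps of idempotent algebras $\Pi_m\to\dots\to\Pi_0=P_n$. By (T1),
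\[
H(B_n)=A_2^{\otimes m}\otimes\Lambda[\vartheta_i:2i<n],\qquad\vartheta_i=\theta_{2i}-\theta_{2i+1}.
\]
This lies in $\delta\ge0$. Truncation therefore gives a canonical $E_2$-map $A_2^{\otimes m}\to B_n$. Let $x^{(i)},y^{(i)}$ generate the $i$th factor, and put $F^{(i)}=(y^{(i)})^2-(x^{(i)})^3$. We obtain $E_2$-maps $\Gamma\to B_n\to A_n$, and hence $B_n^z\to A_n^z$.

\begin{lemma}\label{lem:B}
After changing the signs of some $y^{(i)}$,
\[
H(B_n^z)=S[x^{(i)},y^{(i)}]\big/\bigl(F^{(i)},\ z_jy^{(j)}-z_{j+1}y^{(j+1)}:1\le i\le m,\ 2\le2j<n\bigr),
\]
where $z_{m+1}y^{(m+1)}$ is read as $0$.
\end{lemma}

\begin{proof}
Filter by powers of the $z_i$. By Lemma \ref{lem:cusp}, the first differential is the Koszul differential $\vartheta_j\mapsto\pm2z_jy^{(j)}\pm2z_{j+1}y^{(j+1)}$. These elements form a regular sequence, because $A_2[z]$ is flat over $\Bbbk[zy]$. So the spectral sequence collapses. The relations hold exactly, because the higher filtration vanishes in their bidegree.
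\end{proof}

\begin{lemma}\label{lem:sym}
For $1\le i<m$ there is a ring automorphism $\tau_i$ of $H(A_n^z)$ that acts by the transposition $(i,i+1)$ on the $z_j$ and on the $x^{(j)}$. It is compatible with the identity of $H(A_n)$.
\end{lemma}

\begin{proof}
Conjugate by the braid that crosses the $i$th pair over the $(i+1)$st. This exchanges $e_{2i-1}$ and $e_{2i+1}$ up to shift, so it exchanges the corresponding copies of $P_2$. It fixes $\Pi_m$ and $P_n$. On $A_2^{\otimes m}$ it transposes two factors, up to graded automorphisms of $\Z[\eta^2,\eta^3]$, and these fix $x=\eta^2$. By naturality it acts on the centralizer. It acts trivially on $H(A_n)$, because the braid is equivalent to the unit modulo turnbacks.
\end{proof}

\subsection{Generic splitting}

\begin{lemma}\label{lem:J}
Let $E=P_2\sqcup1$ and $J=\sigma_2\sigma_1^2\sigma_2$. Form $\mathcal Z$ from $E\T_3E$ and $\Bbbk[x]$. There is a map $E\to J'$ in $\mathcal Z$ such that $UJ'\simeq JE$ and $z$ acts by zero on the cone.
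\end{lemma}

\begin{proof}
Let $Y=Ee_2E\la1,2\ra$, and let $J'$ be the cone of the map $I(Y)\to E$ adjoint to $s$. Since $U(z)=0$, adjunction shows that $z$ acts by zero on $I(Y)$. It remains to identify $UI(Y)\to E$ with the fibre $W\to E$ of $E\to JE\simeq\FT_3E$.

Both objects lie in the subcategory generated by $Y$. The functor $G=\Hom(Y,-)$ identifies this subcategory with modules over $\End(Y)=A_2\otimes A_2$. Call the generators of this ring $x,y,x',y'$. Then $G(E)=A_2$ is the diagonal bimodule, and $GUI(Y)=(A_2\otimes A_2)/(x-x')$. By \eqref{eq:twist}, $G(W)$ is a perfect module in an exact sequence
\[
0\to A'\to G(W)\to A_2\to0,
\]
where $A'$ is free over one copy of $A_2$ on a generator of weight $3$.

The element $x-x'$ kills the weight zero generator of $G(W)$, for weight reasons. Suppose $y-y'$ also killed it modulo $\ell$. Then the sequence would split modulo $\ell$, and the diagonal of the cusp would be perfect. This is false, since the cusp is singular. So $GUI(Y)\to G(W)$ is onto. The two sides have equal ranks in each weight, so the map is an isomorphism.
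\end{proof}

\begin{proposition}\label{prop:generic}
The map $B_n^z\to A_n^z$ is generically an equivalence.
\end{proposition}

\begin{proof}
We show that the fibre of $\End(\Pi_j)^z\to\End(\Pi_{j-1})^z$ is generically acyclic for each $j$. It is equivalent to a bounded below complex of finitely generated free $S$-modules. By semicontinuity, it suffices to prove that it is acyclic after setting $z_i=0$ for $i\ne j$ and inverting $z_j$.

Let $E$ be $P_2$ on the $j$th pair. Form $\mathcal Z$ from $E\T_nE$ and $\Bbbk[x^{(j)}]$. The idempotents $\Pi_j$ and $\Pi_{j-1}$ lift canonically to $\mathcal Z$. Let $W\in\mathcal Z$ be the fibre of $\Pi_j\to\Pi_{j-1}$. We must show that $\Hom_{\mathcal Z}(E,W)$ has $z_j$-torsion homology.

Let $L$ be the braid in which the $j$th pair encircles all the strands to its right. It is a product of conjugates $\beta J\beta^{-1}$, where each $\beta$ is a braid on those strands alone. By (T1), each $\beta E$ lifts to an invertible object of $\mathcal Z$. So Lemma \ref{lem:J} gives a map $E\to L'$ in $\mathcal Z$, with $UL'\simeq LE$, on whose cone $z_j$ is nilpotent. Thus, for every $k$, the map
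\[
\Hom_{\mathcal Z}(E,W)\to\Hom_{\mathcal Z}(E,L'^{\,k}W)
\]
is an equivalence after inverting $z_j$.

Let $r=n-2j+2$. Then $UW=\sN_r\Pi_j$, with $\sN_r$ on the last $r$ strands. The full twist on these strands differs from $L$ by twists that $\Pi_j$ absorbs. Hence $U(L'^{\,k}W)\simeq\FT_r^k\sN_r\Pi_j$. By Lemma \ref{lem:conv} and \eqref{eq:homZ}, the target of the map above vanishes in any given degree once $k$ is large.
\end{proof}

\subsection{Two lemmas on modules}

\begin{lemma}\label{lem:formal}
Suppose $H(A_n^z)=\mathcal P/(f_1,\dots,f_r)$, where $\mathcal P$ is a polynomial $S$-algebra on even generators and the $f_i$ form a regular sequence. Then $A_n$ is equivalent to the Koszul complex of the $f_i$ over $\mathcal P/(z)$. In particular, $H(A_n^z)\otimes_S\Bbbk$ injects into $H(A_n)$.
\end{lemma}

\begin{proof}
The twofold bar construction of $\mathcal P$ is a divided power algebra on even classes. Working up through the polynomial degree, we can therefore build the $E_2$-algebra $\mathcal P$ from even cells; compare \cite[Proposition 3.11]{ABM} and \cite[Lemma B.1]{Wag}. The obstructions to an $E_2$-map $\mathcal P\to A_n^z$ realizing the presentation lie in odd homology, so they vanish. This makes $A_n^z$ an algebra in $\Mod(\mathcal P)$. Its unit extends over each $\mathcal P/f_i$. The product of these extensions is an equivalence $\bigotimes_i\mathcal P/f_i\to A_n^z$. Now take the cone of all the $z_i$.
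\end{proof}

The same argument gives an $E_2$-map $S\to\Gamma^z$, so we may regard our modules as complexes over $S$. All the modules $M$ that we meet are of finite type: $H(M)$ is bounded below and finitely generated over $S$ in each degree, and $M/(z)$ is bounded below in weight.

\begin{lemma}\label{lem:cells}
Let $M$ be an $A_n^z$-module of finite type. Suppose that its fibre $V=H(M\otimes_{A_n^z}\Bbbk)$ is $\Bbbk$-free and lies in degrees $\ge d$. Then $M$ is equivalent over $S$ to a complex of finitely generated free modules that begins $S\otimes V^d\to S\otimes V^{d+1}\to\cdots$. If $V=0$, then $M\simeq0$.
\end{lemma}

\begin{proof}
The module $M/(z)$ is filtered by weight, with associated graded $A_n\otimes V$. By Proposition \ref{prop:fibre}, it has a free model over $\Bbbk$ that agrees with $V$ in degrees $\le d+1$. The minimal free model of $M$ over $S$ reduces to the minimal model of $M/(z)$. Add a contractible summand if necessary.
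\end{proof}

\section{The rings \texorpdfstring{$R_n$}{Rn}}\label{s:rings}

In this section we define the rings in Theorem B and prove the facts used to recognize them. Quotients of rings are now ordinary quotients.

\begin{definition}\label{def:R}
Let $m=\lfloor n/2\rfloor\ge1$. Put $p(z)=\prod_{i=1}^m(z-z_i)$, $x(z)=\sum_{j=0}^{m-1}x_jz^j$ and $u=pv$, where
\[
v(z)=\sum_{j=0}^{m-1}v_jz^j\quad(n\text{ odd}),\qquad v(z)=\sum_{j=-1}^{m-2}v_jz^j\quad(n\text{ even}).
\]
In both cases the functions \eqref{eq:c} are even polynomials. The \emph{quadrics} are the $m$ coefficients of $c_2$. The \emph{cubics} are the $m$ coefficients of the remainder of
\[
c_3+t^2\,\frac{p(0)^2-p\bar p}{z^2}\qquad\text{modulo }p\bar p .
\]
As before, $t=0$ if $n$ is odd. Let $R_n$ be the quotient of $S[x_j,v_j,t]$ by the quadrics and cubics. We give $z$, $x(z)$, $u(z)$ and $t$ the bidegrees $(-2,0)$, $(2,2)$, $(4,4)$ and $(n+1,3)$.
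\end{definition}

Write $x^{(i)}=x(z_i)$ and $y^{(i)}=t\,p(0)/z_i$. There is an identity
\begin{equation}\label{eq:CH}
xc_2-c_3=x^3+(x-\bar x)u .
\end{equation}
So, modulo the quadrics and with $z_i$ inverted, the remainder above takes the value $F^{(i)}$ at $z=z_i$.

\begin{lemma}\label{lem:ci}
The quadrics and cubics form a regular sequence. Moreover,
\[
R_{2m+1}\cong R_{2m}[\omega]/\bigl(t,\ v_{-1}+p(0)\omega\bigr),
\]
and the two displayed elements form a regular sequence on $R_{2m}[\omega]$, in either order.
\end{lemma}

\begin{proof}
Replace $v$ by $v+\omega\bar p/z$. This changes neither $c_2$ nor the class of $c_3$ modulo $p\bar p$. It makes the polar coefficient $v_{-1}+p(0)\omega$ and the top coefficient $\pm\omega$. This gives the isomorphism.

The variables are positively graded by $aD-w$ for large $a$. So all the regularity claims follow if $R_{2m+1}\otimes\overline{\mathbb F}_\ell$ has dimension at most $m$. Stratify by the coincidences $z_i=\pm z_j$ and $z_i=0$, and fix $p$ in a stratum. Let $r$ be the number of distinct values of $z_i^2$. The stratum has dimension $r-1$ if $p(0)=0$, and dimension $r$ otherwise.

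Stratify further by $g=\gcd(p,\bar p,x-\bar x)$, and let $d=\deg g$. The condition $g\mid x-\bar x$ imposes $\lfloor d/2\rfloor$ linear conditions on $x$. By \eqref{eq:CH}, $x$ also vanishes at the roots of $p$. This imposes at least $r$ further conditions, because the idempotent of $\overline{\mathbb F}_\ell[z]/p$ supported at $\pm z_i$ satisfies the earlier ones.

For fixed $x$, two solutions $u$ differ by an odd multiple $u'$ of $p$ with $\deg u'<2m$ and $p\bar p\mid(x-\bar x)u'$. Such a $u'$ is $p\bar p/g$ times a polynomial of degree less than $d$ and of fixed parity. This leaves at most $\lceil d/2\rceil$ parameters. Finally, if $d$ is odd then $p(0)=0$. The total dimension is therefore at most $m$.
\end{proof}

For the rest of the section, let $n=2m\ge4$. Let $M$ and $N$ be the parts of $R_{2m}$ of degrees $2$ and $4$. Put
\[
Q_{ij}=(x^{(i)})^2+x^{(i)}x^{(j)}+(x^{(j)})^2\in\Sym^2M .
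\]

\begin{lemma}\label{lem:N}
We have $N=\widetilde N/Sr_0$, where $\widetilde N$ is free with a homogeneous basis containing $x_0^2,v_{-1},v_0$, and
\[
r_0=3x_0^2+2p'(0)v_{-1}+2p(0)v_0 .
\]
In particular, $N$ is reflexive.
\end{lemma}

\begin{proof}
The element $r_0$ is the constant term of $c_2$. For $j\ge1$, we use the coefficient of $z^{2j}$ to eliminate one generator. We eliminate $x_j^2$ if $j$ is odd, $x_{j-1}x_{j+1}$ if $j<m-1$ is even, and $v_{m-2}$ if $j=m-1$ is even. The coefficients involved are $1$ or $2$, and the system is triangular. Thus $N$ has projective dimension at most one. It is free away from the locus $3=p(0)=p'(0)=0$, which has codimension at least three.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $N'$ be the graded quotient of $\Sym^2M\oplus S^{m-1}$ by $m-1$ relations. Suppose the extra generators have weights $2m+2,2m+4,\dots,4m-2$ and the relations have weights $4,8,\dots,4m-4$. Assume that $\Sym^2M\to N'$ is generically an isomorphism, and that $Q_{ij}\in(z_i+z_j)N'$ for all $i<j$. Then $N'\cong N$, compatibly with the maps from $\Sym^2M$.
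\end{lemma}

\begin{proof}
The module $N'/\Sym^2M$ is the cokernel of a square matrix. Its determinant is a unit in $\KK$ and has degree $\binom m2$ in the $z_i$. The element $Q_{ij}$ is not divisible by $z_i+z_j$ in $\Sym^2M$, even modulo $\ell$. So each $z_i+z_j$ divides the determinant, which is therefore a unit times their product. At the prime $(z_i+z_j)$, the module $N'$ is thus obtained from $\Sym^2M$ by adjoining $Q_{ij}/(z_i+z_j)$. At other primes of height one it equals $\Sym^2M$. Since $N'$ has projective dimension at most one, it is torsion-free. The same argument shows that $N'/\ell$ is torsion-free over $S/\ell$.

After eliminating $v_{m-2}$ by the top quadric, $N$ has a presentation of the same shape. The map $v\mapsto pv+\bar p\bar v$ is generically invertible, since $p$ and $\bar p$ are coprime and $\deg(zv)<m$. Evaluating $c_2$ at $z=z_i$ shows that $Q_{ij}$ is divisible by $z_i+z_j$ in $N$, locally at that prime. So $N$ and $N'$ agree at all primes of height one. As $N$ is reflexive, $N'\subset N$. The map $N'/\ell\to N/\ell$ is injective, and the two sides have the same Hilbert series. By Nakayama's lemma, $N'=N$.
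\end{proof}

\begin{lemma}\label{lem:six}
The degree $6$ part of $R_{2m}$ is torsion-free over $S$.
\end{lemma}

\begin{proof}
Its relations are generically independent, so it has projective dimension at most one. It suffices to localize at a prime $\mathfrak p$ of height one. By the previous proof, the quotient by the quadrics alone is flat there. So we must check that the cubics are linearly independent in that quotient modulo $\mathfrak p$. We may set $t=0$.

If $\mathfrak p$ contains no $z_i\pm z_j$, the quotient is a polynomial ring and the cubics span the same module as the $(x^{(k)})^3$. If $\mathfrak p=(z_i\mp z_j)$, we must replace $(x^{(j)})^3$ by $((x^{(i)})^3-(x^{(j)})^3)/(z_i\mp z_j)$.

For $\mathfrak p=(z_i-z_j)$, this element reduces to $3(x^{(i)})^2a$, where $a=(x^{(i)}-x^{(j)})/(z_i-z_j)$ is one of the polynomial generators. For $\mathfrak p=(z_i+z_j)$, it reduces to $(x^{(i)}-x^{(j)})b$, where $b=Q_{ij}/(z_i+z_j)$ is a new generator and the only relation is $Q_{ij}=0$. In both cases the residue characteristic is zero, and the $m$ elements are independent.
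\end{proof}

\section{The homology of the projectors}\label{s:proof}

We prove by induction on $n$ that there is an isomorphism of $S$-algebras $H(A_n^z)\cong R_n$ taking $x^{(i)}$ to $x(z_i)$. For $n=2$, Lemma \ref{lem:B} gives $H(A_2^z)=A_2[z_1]=R_2$. By Lemma \ref{lem:B} and Proposition \ref{prop:generic}, we know $H(A_n^z)$ generically for every $n$. We use this without further comment.

\subsection{From $2m$ strands to $2m+1$}

Let $B=A_{2m}^z$ and $B'=A_{2m+1}^z$, and assume $H(B)=R_{2m}$. The fibre $B'\otimes_B\Bbbk$ is $\Phi_{2m+1}$. Its generators $x$ and $\xi$ are both odd.

\emph{Step 1: the first relation.} Apply Lemma \ref{lem:cells} to the cone of $B\to B'$. Its first differential $Sx\to S\xi$ vanishes by parity. The connecting map sends $x$ into $H^3(B)=St$. By weight, the image is a constant multiple of $t$. The constant is a unit, because $H^3(B')$ is generically zero. We obtain a $B$-module map $B/t\to B'$ whose image on fibres is spanned by $1$ and $x$. By Lemma \ref{lem:ci}, $H(B/t)=R_{2m}/t$ is even.

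\emph{Step 2: a new generator.} The cone $W$ of $B/t\to B'$ begins with $S\xi\xrightarrow{\lambda}Sx^2$, in degrees $3$ and $4$. Here $\lambda$ has degree $m$ in the $z_i$. Since $W$ is generically acyclic, $\lambda$ is a unit in $\KK$. Hence $H^3(W)=0$ and $H^4(W)=S/\lambda$. The generator is even, so it lifts to a class $\omega\in H^4(B')$. Writing $N=H^4(B)$, we get
\[
H^4(B')=(N\oplus S\omega)/Sg,\qquad g=g_0+\lambda\omega,
\]
for some $g_0\in N$ of weight $2m+2$.

\emph{Step 3: generation.} We claim that if $g$ is a nonzerodivisor on $(R_{2m}/t)[\omega]$, then
\begin{equation}\label{eq:odd}
H(B')=R_{2m}[\omega]/(t,g).
\end{equation}
Let $B\la\omega\ra$ be the free algebra on $\omega$ in $\Mod(B)$. Its map to $B'$ extends over the cone of right multiplication by $g$. Multiplying with the map from Step 1 gives
\[
(B\la\omega\ra/g)\otimes_BB/t\to B'.
\]
The homology of the source is the right side of \eqref{eq:odd}. Let $\gamma$ be the cell that kills $g$. Modulo $B/t$, our map takes $S\gamma\xrightarrow{\lambda}S\omega$ to $S\xi\xrightarrow{\lambda}Sx^2$. It is invertible on the second terms, and hence on the first. So on fibres it sends a basis to unit multiples of the elements $x^{2j}\xi^ax^b$, with $j\ge0$ and $a,b\in\{0,1\}$. These form a basis by Proposition \ref{prop:fibre}. By Lemma \ref{lem:cells}, the map is an equivalence.

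\emph{Step 4: the relation $g$ when $m=1$.} Here $g=cx_0^2+\lambda\omega$, where $c\in\Bbbk$ and $\lambda$ is a unit times $z_1$. This is a nonzerodivisor for any $c$. By \eqref{eq:odd} and Lemma \ref{lem:formal}, $A_3$ is the Koszul complex of $cx_0^2$ and $x_0^3$ over $\Bbbk[x_0,\omega]$.

The class $\vartheta=\pm ss'$ vanishes in $H(A_3)$. By Lemma \ref{lem:cusp}, so does $3x_0^2=\pm\{\vartheta,y\}$. Hence $c$ divides $3$. If $\ell=3$ and $c$ were a unit, then $H(A_3)$ would be torsion-free. This contradicts the $3$-torsion in the stable homology of $3$-strand torus links \cite[Theorem 8.2 and Figure 9]{Schutz}. So $c$ is a unit times $3$. Since $3x_0^2=-2v_{-1}$ in $R_2$, Lemma \ref{lem:ci} gives $H(A_3^z)=R_3$. In particular, $3(x^{(1)})^2$ is divisible by $z_1$ in this ring.

\emph{Step 5: the relation $g$ when $m\ge2$.} Include $\T_3$ on the last three strands, and apply Lemma \ref{lem:sym}. We find that $3(x^{(i)})^2\in z_iH^4(B')$ for every $i$. Use the presentation of Lemma \ref{lem:N}. For some $f_i,a_i\in S$, we have
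\[
3x_0^2\equiv f_i(g_0+\lambda\omega)+a_ir_0\pmod{z_i}\qquad\text{in }\widetilde N\oplus S\omega .
\]
The element $g_0$ has weight greater than $4$, so it does not involve $x_0^2$. Hence $a_i\equiv1$, and
\[
f_ig_0\equiv-2p'(0)v_{-1},\qquad f_i\lambda\equiv0\pmod{z_i}.
\]
Now $p'(0)$ is nonzero modulo $(\ell,z_i)$. So $f_i\not\equiv0$, and $z_i$ divides $\lambda$. Therefore $\lambda$ is a unit times $p(0)$. Also $g_0\equiv cv_{-1}$ modulo $z_i$, where $c$ is the coefficient of $v_{-1}$ in $g_0$. By weight, $c$ is a constant. It divides $2p'(0)$ modulo $z_i$, so it is a unit.

As this holds for all $i$, we have $g_0-cv_{-1}\in p(0)\widetilde N$. After translating and rescaling $\omega$, we may take $g=v_{-1}+p(0)\omega$. Lemma \ref{lem:ci} and \eqref{eq:odd} now give $H(B')=R_{2m+1}$.

\subsection{From $2m-1$ strands to $2m$}

Let $m\ge2$ and $B=A_{2m-1}^z$, and assume $H(B)=R_{2m-1}$. Write $R'=H(A_{2m}^z)$.

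\emph{Step 1: the shape of a presentation.} The centralizer $A_{2m}^z/z_m$ is an algebra over $B$. Its fibre is $\Phi_{2m}$, which is even. Apply Lemma \ref{lem:cells} to the cone of the unit. By parity, $x$ lifts to a class in this cone, and then to the algebra. Take the cone again to lift $\xi$ to a class $t$. By Proposition \ref{prop:fibre} and Lemma \ref{lem:cells},
\begin{equation}\label{eq:free}
A_{2m}^z/z_m\ \text{ is a free $B$-module on }\{x^j,x^jt\}_{j\ge0}.
\end{equation}
So its homology is obtained from $R_{2m-1}$ by adjoining $x$ and $t$, with one relation that is monic quadratic in $t$.

This homology is even. By Nakayama's lemma, $R'$ is even and $z_m$ is a nonzerodivisor on it. The presentation therefore lifts. Thus $R'$ is a polynomial $S$-algebra modulo a regular sequence, with generators and relations as follows.
\[
\begin{array}{c|c|l}
&\text{degree}&\text{weights}\\\hline
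\text{generators}&2&2,4,\dots,2m\\
&3&2m+1\quad(\text{the class }t)\\
&4&2m+2,2m+4,\dots,4m-2\\\hline
\text{relations}&4&4,8,\dots,4m-4\\
&6&6,10,\dots,4m+2
\end{array}
\]
The last relation is monic in $t$. Let $\mathcal U$ be the quotient by the relations of degree $4$ alone.

\emph{Step 2: degrees $2$ and $3$.} The degree $2$ part $M'$ of $R'$ is free, and generically it has basis $x^{(1)},\dots,x^{(m)}$. Hence $\tau_i$ is an involution of $M'$. By Lemmas \ref{lem:sym} and \ref{lem:formal}, it is the identity modulo $(z)$. On $M'/(z_i-z_{i+1})$ it is linear, and its $(-1)$-eigenspace is a summand that vanishes modulo $(z)$. So that eigenspace is zero.

It follows that $\partial_i=(1-\tau_i)/(z_i-z_{i+1})$ preserves $M'$. The divided differences $\partial_{j-1}\cdots\partial_1x^{(1)}$, for $1\le j\le m$, have weights $2,\dots,2m$ and are generically a basis. Their determinant with respect to the generators is a constant and a unit in $\KK$. So they are a basis of $M'$. By Newton interpolation, $M'$ has a basis $x_0,\dots,x_{m-1}$ with $x^{(i)}=x(z_i)$. We identify $M'$ with $M$.

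In degree $3$, we have $y^{(i)}=f_it$, where $f_i$ has degree $m-1$ in the $z_j$ and is a unit in $\KK$. By Lemma \ref{lem:B}, the product $z_if_i$ is independent of $i$. After rescaling $t$, we get $y^{(i)}=t\,p(0)/z_i$.

\emph{Step 3: degree $4$ when $m=2$.} There is one generator $\omega$ and one relation $\varphi+\lambda\omega$, where $\varphi\in\Sym^2M$ and $\lambda$ is linear in the $z_i$. Reducing to $R_3$, we may assume that $\varphi\equiv3x_0^2$ modulo $(z)$, and that $\lambda\equiv z_1$ modulo $z_2$. The quotient of $H^4(A_4^z)$ by $\Sym^2M$ is $S/\lambda$, and $\tau_1$ acts on it. Hence $\lambda=z_1\pm z_2$.

The relation $F^{(1)}$ reduces to a generating cubic of $R_3$. So we may take the relations of degree $6$ to be $F^{(1)}$ and $t^2+\beta$, where $\beta$ does not involve $t$. In $\mathcal U$ we then have $F^{(2)}=aF^{(1)}+\Delta(t^2+\beta)$, for some $a\in\Bbbk$ and $\Delta\in S$. Separating the $t^2$ term gives
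\[
\Delta=z_1^2-az_2^2,\qquad a(x^{(1)})^3-(x^{(2)})^3=\Delta\beta .
\]
At a point of $\overline\Q{}^2$ where $\lambda(z_1-z_2)\ne0$, the ring $\mathcal U$ specializes to a polynomial ring on $x^{(1)},x^{(2)},t$. So $\Delta$ cannot vanish at such a point. This forces $a=1$ and $\lambda=z_1+z_2$.

Reduce the last identity modulo $\lambda$. We see that $\varphi$ divides $(x^{(1)})^3-(x^{(2)})^3=2z_1x_1Q_{12}$ in $\Q[z_1,x_0,x_1]$. Both $\varphi$ and $Q_{12}$ are quadratic in $x_0$ with leading term $3x_0^2$. So $\varphi\equiv Q_{12}$ modulo $\lambda$. We have shown that $Q_{12}$ is divisible by $z_1+z_2$ in $H(A_4^z)$.

\emph{Step 4: degree $4$ in general.} Include $\T_4$ on the first four strands, and apply Lemma \ref{lem:sym}. Then $Q_{ij}$ is divisible by $z_i+z_j$ in $R'$ for all $i<j$. By Lemma \ref{lem:unique}, the degree $4$ part of $R'$ is $N$. The ring $\mathcal U$ is determined by $M$, $t$ and the map $\Sym^2M\to N$. It is therefore the quotient of $S[x_j,v_j,t]$ by the quadrics of Definition \ref{def:R}.

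\emph{Step 5: degree $6$.} In $\mathcal U$, let $\mathcal B'$ be the $S$-span of the degree $6$ relations of $R'$, and let $\mathcal B$ be the span of the cubics. Generically, both are free on $F^{(1)},\dots,F^{(m)}$. Lemma \ref{lem:six} gives $\mathcal B'\subset\mathcal B$. Both modules have generators of weights $6,10,\dots,4m+2$. So the determinant of the inclusion is a constant, and it is a unit in $\KK$. Hence $\mathcal B'=\mathcal B$ and $R'=R_{2m}$.

This completes the induction and the proof of Theorem B.\qed

\subsection{Specialization}

\begin{proof}[Proof of Theorem A]
By Theorem B and Lemmas \ref{lem:formal} and \ref{lem:ci}, $A_n$ is the Koszul complex of the quadrics and cubics with $p=z^m$. The coefficient of $t^2$ becomes $(-1)^{m-1}z^{n-2}$. The sign can be removed by substituting $x\mapsto-x$, which negates $c_3$. So $A_n\simeq\mathcal K_n\otimes\Z_{(\ell)}$, and \eqref{eq:unknot} gives the stated gradings. This holds for every odd prime $\ell$. The groups are finitely generated over $\Z[\frac12]$ in each bidegree, so the theorem follows.
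\end{proof}

\begin{proof}[Proof of Theorem C]
For (1), reduce \eqref{eq:free} modulo $(z)$. For (2), the only monomial in that bidegree is $x_0^2$, and $d\alpha_0=3x_0^2$.

For (3), $H(\mathcal K_n)\otimes\Q$ is a finitely generated module over the polynomial ring. Its support is the zero set of the equations, and $d_n$ is the dimension of this set. By (1), we may take $n=2m+1$. Write $x=a+b$, with $a$ even and $b$ odd, and let $u_-$ be the odd part of $u$.

The equation $c_2=0$ determines the even part of $u$. It can be solved exactly when $z^m$ divides $3a^2+b^2$. The orders of $a^2$ and $b^2$ differ modulo $4$, so this means that $a$ and $b$ both vanish to order at least $m/2$. By \eqref{eq:CH}, the remaining condition is
\[
a^3+3ab^2+2b\,u_-\equiv0\pmod{z^{2m}} .
\]
Up to bounded errors, $a$ has $m/4$ parameters. If $b$ has order $d\le m$, with $d=m$ when $b=0$, then $b$ has $(m-d)/2$ parameters and $u_-$ has at most $d/2$. So $d_n\le3m/4+O(1)$. The equation for $u_-$ is solvable when $d$ is as small as possible and $a$ has order at least $m/2+1$. This gives the matching lower bound.
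\end{proof}

\end{document}
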